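\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\ctr}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
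\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\Large\textsf{\textbf{Smoothings of Fuchsian singularities \\ and K3 surfaces}}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent\small
\textsc{Abstract}
A Fuchsian singularity of any genus is smoothable if and only if its marked curve is a limit of curves on K3 surfaces, and each of its Milnor fibres is the complement of a star of curves in a K3 surface. This includes the cones over all canonical curves. We deduce it from a local-to-global principle: a normal projective surface with trivial canonical sheaf is smoothable as soon as its singular points are, even when there are local-to-global obstructions.
\end{quotation}

%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
The canonical ring of a compact hyperbolic orbifold curve defines a Gorenstein surface with one singular point, a Fuchsian singularity. Triangle singularities and cones over canonical curves are the best known examples. If the curve lies on a K3 surface, with chains of $(-2)$-curves attached at the orbifold points, then Pinkham's construction \cite{P} gives a deformation of negative weight, and the singularity is smoothable. Ebeling and Ploog \cite{EP} express the Poincar\'e series of a Fuchsian singularity through two Coxeter elements. To lift these to functors on a K3 surface, they assume that a smoothing of negative weight exists.

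Do K3 surfaces account for all smoothings? For triangle singularities they do, by work of Looijenga \cite{Lo1}. In general there are two difficulties. Deformations of positive weight do not extend to the compactified surface with its boundary, and the deformation space is obstructed. So a smoothing component might have no smooth fibre of non-positive weight. One dimension higher, this really happens \cite{CS}.

We prove that it never happens for Fuchsian singularities. In particular, the cone over a canonical curve is smoothable exactly when the curve is a limit of curves on K3 surfaces, and the hypothesis of \cite{EP} can be weakened to smoothability. The reason is a theorem on all normal projective surfaces with trivial canonical sheaf. Its proof shows that the local-to-global obstructions can be cancelled in directions in which the volume of the Milnor fibre changes slowly.

%%%%%%%%%%%%%%%%%%%%%%
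\section{Volumes of Milnor fibres} \label{sec:volume}
We work with complex analytic spaces and shrink representatives of germs when necessary. Let $\Delta$ be a disc with coordinate $t$. A \emph{smoothing} is a flat deformation over $\Delta$ whose fibres over $t\neq0$ are smooth.

By a \emph{versal family} we mean a flat map $\fX\to T$, whose fibres $X_s$ are normal Gorenstein surfaces, with three properties. The singular points of the fibres form a subspace which is finite over $T$. For every $w\in T$, the family is a versal deformation of the germ of $X_w$ along its singular set $\Sigma_w$. The relative dualising sheaf has a generator $\omega$. By openness of versality \cite{Fl}, the semiuniversal deformation of finitely many normal Gorenstein surface singularities is represented by a versal family. Its product with $\CC^k$ is again one.

The base $T$ is smooth at all points with smooth fibre. An irreducible component containing such points is a \emph{smoothing component}. Every smoothing of a singularity belongs to a unique smoothing component of the semiuniversal deformation.

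Fix $w\in T$. Let $X$ be a small Stein neighbourhood of $\Sigma_w$ in $X_w$ and put $X^\circ:=X\setminus\Sigma_w$. Cohomology classes are understood as germs along $\Sigma_w$. The smooth part of the family has a Kodaira-Spencer map
\[ \kappa_w\colon T_wT\to H^1(X^\circ,\Theta), \]
defined on the Zariski tangent space. Contraction with $\omega$ identifies $\Theta$ with $\Omega^1$ on $X^\circ$. For a good resolution $\tX\to X$, i.e.\ one whose exceptional divisor $\Gamma$ has simple normal crossings, define
\[ P(\tX):=\mathrm{im}\big(H^1(\tX,\Omega^1_{\tX}(\log\Gamma))\to H^1(X^\circ,\Omega^1)=H^1(X^\circ,\Theta)\big). \]
This is an $\cO_X$-submodule, so it does not depend on the generator $\omega$.

Suppose $\Sigma_w\neq\emptyset$. Choose a smooth function $\chi\colon\fX\to[0,1]$ with compact support which equals $1$ near $\Sigma_w$. For $s$ near $w$ with $X_s$ smooth, define the \emph{volume}
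\[ h(s):=\int_{X_s}\chi\,\omega\wedge\overline\omega . \]
It is a smooth function of $s$, bounded below by a positive constant. Let $v$ be a tangent vector of type $(1,0)$ at $s$, and let $\zeta$ be a smooth vector field of type $(1,0)$ along $X_s$ which lifts $v$. Then
\begin{equation} \label{eq:derivative}
 dh(v)=\int_{X_s}\big(\zeta(\chi)+\chi\dv\zeta\big)\,\omega\wedge\overline\omega .
\end{equation}
Here $\dv\zeta=\zeta(u)/u+\sum_i\partial a_i/\partial z_i$ if, in local coordinates, $\omega=u\,dz_1\wedge dz_2$ and $\zeta=v+\sum_i a_i\,\partial/\partial z_i$. Adding to $\zeta$ a field $\xi$ tangent to the fibre adds $\partial(\xi\ctr\omega)$ to $(\dv\zeta)\,\omega$.

\begin{example}
Let $f$ be a non-singular ternary form of degree $d$. As $t\to0$, the volume of $\{f=t\}$ stays bounded for $d=2$. It grows like $|\log|t||$ for $d=3$ and like $|t|^{2(3-d)/d}$ for $d\geq4$.
\end{example}

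\begin{lemma} \label{lem:finite}
If $h$ is bounded on a sequence of points tending to $w$, then $X_w$ has only rational double points.
\end{lemma}

\begin{proof}
By Fatou's lemma, $\omega$ is square integrable near $\Sigma_w$ on $X_w$. So it extends holomorphically to a resolution, and the singularities are rational \cite{La}. They are also Gorenstein.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{The result: Smoothable Fuchsian singularities} \label{sec:result}
Fix a \emph{signature} $(g;\alpha_1,\dotsc,\alpha_r)$, that is, integers $g\geq0$, $r\geq0$ and $\alpha_i\geq2$ with $2g-2+\sum_i(1-\frac1{\alpha_i})>0$. Let $(C;p_1,\dotsc,p_r)$ be a point of $M_{g,r}$, the moduli space of smooth marked curves. The associated \emph{Fuchsian singularity} is the vertex $x$ of $\Spec A$, where
\[ A:=\bigoplus_{k\geq0}H^0(C,\cO_C(\lfloor kD\rfloor)),\qquad
   D:=K_C+\sum_{i=1}^r\big(1-\tfrac1{\alpha_i}\big)p_i . \]
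For $r=0$, this is the canonical ring of $C$.

A \emph{star} of the given signature on a smooth surface is a normal crossing curve $\cE$ of the following shape. It has a smooth central curve $E$ of genus $g$ with $E^2=2g-2$, and $r$ disjoint chains $E^i_1,\dotsc,E^i_{\alpha_i-1}$ of smooth rational $(-2)$-curves. The $i$-th chain meets $E$ in one point, which lies on $E^i_{\alpha_i-1}$. We call $E$ with these $r$ points the \emph{core} of the star. Let
\[ \cK\subset M_{g,r} \]
be the set of cores of stars of this signature on K3 surfaces.

The surface $\Proj A[t]$, with $\deg t=1$, compactifies $\Spec A$. It has trivial canonical sheaf and points of type $A_{\alpha_i-1}$ on the boundary. Resolving these points minimally gives a projective surface $Z_A$ with trivial canonical sheaf and $H^1(\cO_{Z_A})=0$, whose only singular point is $x$. The complement of $\Spec A$ in $Z_A$ is a star with core $(C;p_1,\dotsc,p_r)$. See \cite[\S6]{P} and \cite[\S2]{EP}.

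\begin{theorem} \label{thm:fuchs}
For a Fuchsian singularity, the following are equivalent.
\begin{itemize}
\item[\upshape(i)] The singularity is smoothable.
\item[\upshape(ii)] The surface $Z_A$ has a smoothing by projective K3 surfaces in which its boundary extends to a family of stars.
\item[\upshape(iii)] The marked curve $(C;p_1,\dotsc,p_r)$ lies in the closure of $\cK$.
\end{itemize}
Moreover, every smoothing component contains a smoothing induced by a family as in \upshape(ii).
\end{theorem}

In Pinkham's language, (ii) is a smoothing of non-positive weight. The main point is that (i) implies (ii), and this is a case of the next theorem.

\begin{theorem} \label{thm:main}
Let $Z$ be a normal projective surface with $\omega_Z\cong\cO_Z$ and $H^1(\cO_Z)=0$. Suppose that each singular point of $Z$ is smoothable, and choose a smoothing component for each. Then there is a smoothing $\cZ\to\Delta$ of $Z$ whose germs at the singular points belong to the chosen components, and to which every line bundle on $Z$ extends. Its smooth fibres are projective K3 surfaces.
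\end{theorem}

\begin{remark}
If $H^2(Z,\Theta_Z)=0$, then all local deformations globalise. This is the case for rational double points (Burns and Wahl \cite{BW}) and for a single simple elliptic or cusp point (Wahl \cite{W1}). Arbarello, Bruno and Sernesi \cite{ABS} pass from local to global smoothability for surfaces with canonical hyperplane sections which are not cones; the surfaces to which they apply this are rational or ruled over an elliptic curve.

In general, $H^2(Z,\Theta_Z)$ is dual to $H^0(Z,\Theta_Z)$. For $Z_A$, the latter contains the Euler field and the $g$ fields corresponding to holomorphic forms on $C$. We will see that, for smoothable singularities, every class in $H^2(Z,\Theta_Z)$ obstructs some local deformation. The theorem therefore makes no claim about globalising a given local smoothing.
\end{remark}

\begin{remark}
For $g=0$ and $r=3$, Theorem~\ref{thm:fuchs} goes back to Looijenga \cite{Lo1}. For $r=0$, Wahl \cite{W2} related the deformations of weight $-1$ to the cokernel of his Gaussian map. By \cite{ABS}, a Brill-Noether-Petri curve of genus $g\geq12$ lies on a K3 surface or on a limit of such surfaces if and only if this map is not surjective. Theorem~\ref{thm:fuchs} characterises the closure of $\cK$ with no condition on the curve.
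\end{remark}

\begin{remark}
The closure in (iii) is needed. General du Val curves of odd genus $g\geq13$ are limits of curves on K3 surfaces but lie on none \cite{AB,ABS}. The dimension matters as well. Coughlan and Sano \cite{CS} show that the affine cone over a canonically embedded surface of bidegree $(3,4)$ in $\PP^1\times\PP^2$ is smoothable while the projective cone is not. So the analogues of both theorems fail for threefolds.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%
\section{The proof}
There are three local steps. We extend the classes in $P(\tX)$ along an arbitrary smoothing. We show that the resulting vector fields change the volume slowly. We deduce that equations which are transversal to these fields have a solution whose fibre has only rational double points. After this, Theorem~\ref{thm:main} follows by induction on $h^2(Z,\Theta_Z)$.

The idea of producing deformations from logarithmic forms on a resolution is taken from the theory of singular Calabi-Yau varieties \cite{NS,FL}. Here it is applied to the total space of a smoothing.

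\subsection{Extending logarithmic classes}
Let $\cX\to\Delta$ be a Stein representative of a smoothing of finitely many normal surface singularities $(X,\Sigma)$, and put $\cX^\circ:=\cX\setminus\Sigma$. These germs are algebraic \cite[Appendix]{Lo2}. After a base change $t\mapsto t^e$, there is a \emph{semistable resolution} $\pi\colon\cY\to\cX$ (\cite{KKMS}, \cite[\S2]{St1}). This means that $\cY$ is smooth, $\pi$ is projective and an isomorphism over $\cX^\circ$, and the fibre over $0$ is a reduced simple normal crossing divisor
\[ \cY_0=\tX+W,\qquad W=\pi^{-1}(\Sigma). \]
The strict transform $\tX$ is a good resolution of $X$ with exceptional divisor $\Gamma=\tX\cap W$. Write $\Lambda^p:=\Omega^p_{\cY/\Delta}(\log\cY_0)$. These sheaves are locally free, $\Lambda^2\cong\omega_\cY$, and $\Lambda^1|_{\tX}=\Omega^1_{\tX}(\log\Gamma)$. We use three known results.
\begin{itemize}
\item[(a)] $H^1(\cY,\Lambda^2)=0$, by Grauert-Riemenschneider vanishing.
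\item[(b)] $H^j(\cY,\Omega^p_\cY(\log\cY_0)(-\cY_0))=0$ for $p+j>3$. This is Steenbrink's vanishing theorem \cite[Theorem~2]{St2} for the threefold $\cX$ and its closed subset $X$.
\item[(c)] $\mathbb{H}^1(W,\Lambda^\bullet|_W)=0$. Indeed, this complex computes the cohomology of the Milnor fibres \cite[\S2]{St1}, and their first Betti numbers vanish by Greuel and Steenbrink \cite{GS}.
\end{itemize}

\begin{proposition} \label{prop:extend}
The restriction $H^1(\cY,\Lambda^1)\to H^1(\tX,\Omega^1_{\tX}(\log\Gamma))$ is surjective.
\end{proposition}

\begin{proof}
The wedge product with $dt/t$ gives an exact sequence
\[ 0\to\Lambda^1\to\Omega^2_\cY(\log\cY_0)\to\Lambda^2\to0 . \]
The divisor $\cY_0$ is principal, so $H^2$ of the middle term vanishes by (b). With (a) we get $H^2(\cY,\Lambda^1)=0$. As the kernel of $\Lambda^1\to\Lambda^1|_{\cY_0}$ is $t\Lambda^1\cong\Lambda^1$, the map $H^1(\Lambda^1)\to H^1(\Lambda^1|_{\cY_0})$ is onto. In view of the sequence
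\[ 0\to\Lambda^1(-\tX)|_W\to\Lambda^1|_{\cY_0}\to\Lambda^1|_{\tX}\to0, \]
it remains to prove $H^2(W,\Lambda^1(-\tX)|_W)=0$.

The projective surface $W$ has dualising sheaf $\omega_\cY(W)|_W\cong\Lambda^2(-\tX)|_W$. Since $(\Lambda^1)^\vee\otimes\Lambda^2\cong\Lambda^1$, our group is dual to $H^0(W,\Lambda^1|_W)$. A section $\alpha$ of $\Lambda^1|_W$ restricts to a logarithmic $1$-form on each component of $W$, and such forms are closed \cite[3.2.14]{De}. Hence $d\alpha=0$. Global functions on $W$ are locally constant, so the closed sections of $\Lambda^1|_W$ inject into $\mathbb{H}^1(W,\Lambda^\bullet|_W)$. Now (c) gives $\alpha=0$.
\end{proof}

\subsection{Vector fields which change the volume slowly}
Let $\fX\to T$ be a versal family and let $w\in T$ have singular fibre. A \emph{smoothing arc} at $w$ is a map $\gamma\colon\Delta\to T$ with $\gamma(0)=w$ and $X_{\gamma(t)}$ smooth for $t\neq0$. A \emph{vector field along $\gamma$} is an extension of $\gamma$ to $\Delta\times\Spec\CC[\varepsilon]/(\varepsilon^2)$. It consists of vectors $v(t)\in T_{\gamma(t)}T$ whose ambient coordinates are holomorphic in $t$, also at $t=0$.

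\begin{proposition} \label{prop:slow}
Let $\gamma$ be a smoothing arc at $w$ whose total space has a semistable resolution $\cY$, with $\tX\subset\cY$ as above. For every $\xi_0\in P(\tX)$, there is a vector field $v$ along $\gamma$ with $\kappa_w(v(0))=\xi_0$ and
\begin{equation} \label{eq:slow}
 dh(v(t))/h(\gamma(t))=O(|\log|t||)\quad\text{as } t\to0 ,
\end{equation}
for every cut-off function $\chi$ with sufficiently small support.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:extend}, the class $\xi_0\ctr\omega$ is the restriction of some $\eta\in H^1(\cY,\Lambda^1)$. On $\cX^\circ$, we write $\eta=\xi\ctr\omega$ with $\xi\in H^1(\cX^\circ,\Theta_{\cX/\Delta})$. As $\cX$ has depth $3$ along $\Sigma$, restriction gives an isomorphism
\[ \Ext^1(\Omega^1_{\cX/\Delta},\cO_\cX)\cong H^1(\cX^\circ,\Theta_{\cX/\Delta}). \]
So $\xi$ comes from a flat extension of $\cX$ to $\Delta\times\Spec\CC[\varepsilon]/(\varepsilon^2)$. By versality, this is induced by a vector field $v$ along $\gamma$. Restricting to $t=0$ gives $\kappa_w(v(0))=\xi_0$.

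Represent $\eta$ by a cocycle $\eta_{ab}$ on an open cover $(U_a)$ of $\cY$. The holomorphic lifts of $v$ over $\cX^\circ$ form a torsor under $\Theta_{\cX/\Delta}$ with class $\xi$. Hence there are holomorphic lifts $\zeta_a$ on $U_a\setminus W$ with $(\zeta_a-\zeta_b)\ctr\omega=\eta_{ab}$. It follows that
\[ (\dv\zeta_a-\dv\zeta_b)\,\omega=d\eta_{ab} . \]
By (a), we can write $d\eta_{ab}=\theta_a-\theta_b$ with $\theta_a\in H^0(U_a,\Lambda^2)$. The functions $\dv\zeta_a-\theta_a/\omega$ then glue to a holomorphic function $f$ on $\cX^\circ$. It extends to $\cX$ by normality.

Take a smooth partition of unity $(\rho_a)$ on $\cY$ subordinate to the cover, and put $\zeta:=\sum_a\rho_a\zeta_a$. On $U_b\setminus W$ we have $\zeta=\zeta_b+\sum_a\rho_a(\zeta_a-\zeta_b)$, and so
\[ (\dv\zeta)\,\omega=f\omega+\beta,\qquad
   \beta=\theta_b+\partial\Big(\sum\nolimits_a\rho_a\eta_{ab}\Big). \]
The second formula shows that $\beta$ is a smooth section of $\Lambda^2$ on all of $\cY$. Near a triple point of $\cY_0$, we have $t=z_1z_2z_3$, and $\Lambda^2$ is generated by $\frac{dz_1}{z_1}\wedge\frac{dz_2}{z_2}$. This form has squared $L^2$-norm $O(|\log|t||^2)$ on the fibre over $t$. At other points of $\cY_0$ the growth is smaller. Therefore $\int_{X_{\gamma(t)}}\chi\,\beta\wedge\overline\beta=O(|\log|t||^2)$.

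Now apply \eqref{eq:derivative}. The term with $\zeta(\chi)$ is bounded, because $d\chi$ vanishes near $\Sigma_w$. The term with $f$ is $O(h)$. By the Cauchy-Schwarz inequality, the term $\int\chi\,\beta\wedge\overline\omega$ is $O(|\log|t||\sqrt h)$. Since $h$ is bounded below, \eqref{eq:slow} follows.
\end{proof}

\subsection{Transversal equations}
We call a holomorphic map $F\colon T\to\CC^q$ \emph{transversal} at $w$ if $dF_w=\lambda\circ\kappa_w$ for a linear map $\lambda\colon H^1(X^\circ,\Theta)\to\CC^q$ such that $\lambda(P(\tX))=\CC^q$ for every good resolution $\tX$.

\begin{proposition} \label{prop:transversal}
Let $B$ be a smoothing component of a versal family $\fX\to T$, and let $F\colon T\to\CC^q$ be holomorphic. Suppose that $B\cap F^{-1}(0)$ is not empty and that $F$ is transversal at all of its points. Then some fibre over $B\cap F^{-1}(0)$ has at most rational double points.
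\end{proposition}

\begin{proof}
We may assume that all fibres over $B\cap F^{-1}(0)$ are singular. In particular, $F$ does not vanish identically on $B$. We construct a smoothing arc on which the volume is bounded.

\emph{Choice of coordinates.}
Let $B'$ be the normalisation of the blow-up of $B$ in the ideal $(F_1,\dotsc,F_q)$. It is finite over $B\times\PP^{q-1}$, and the zeros of $F$ on $B'$ form a non-empty divisor. Let $G$ be an irreducible component of this divisor and $b$ a general point of $G$. Then $B'$ and $G$ are smooth at $b$, and $G\to B\times\PP^{q-1}$ is an immersion there. Near $b$, all zeros of $F$ and all points with singular fibre lie on $G$.

After renumbering, the functions $u_i:=F_i/F_1$ are holomorphic at $b$. Choose a local equation $t$ of $G$ such that $F_1=t^m$ with $m\geq1$. Complete it to coordinates $(t,y_1,\dotsc,y_d)$ on a neighbourhood $N$ of $b$. By the immersion property, we can take each $y_k$ to be either an ambient coordinate of $T$ or one of the $u_i$. Where $t\neq0$, the map $N\to T$ is a local isomorphism.

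\emph{The directions along $G$.}
Let $\fX_N$ be the family induced over $N$. Choose a resolution $\fX'\to\fX_N$ which is an isomorphism over $t\neq0$ and on which $\{t=0\}$ has simple normal crossing support. By Sard's theorem, there is a regular value $y^0$ for the restrictions of $y=(y_1,\dotsc,y_d)$ to all strata of this divisor. Let $\gamma$ be the smoothing arc $t\mapsto(t,y^0)$, let $w\in T$ be its origin, and let $h$ be a volume function at $w$. We claim that
\begin{equation} \label{eq:along}
 \partial h/\partial y_k=O(h)\quad\text{along }\gamma .
\end{equation}
Every point of $\fX'$ over $(0,y^0)$ has local coordinates $(z_1,z_2,z_3,y)$ in which $t$ is a monomial in the $z_i$. The meromorphic form $\omega\wedge dt\wedge dy$ has no zeros or poles where $t\neq0$. Hence it is $dz\wedge dy$ times a unit times a Laurent monomial in the $z_i$. The coordinate field $\partial/\partial y_k$ of this chart therefore lifts $\partial/\partial y_k$ from $N$ and has holomorphic divergence. Patching these fields by a partition of unity on $\fX'$ gives a smooth lift with bounded divergence over the support of $\chi$. Formula \eqref{eq:derivative} yields \eqref{eq:along}.

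\emph{The direction normal to $G$.}
After a base change $t=\tau^e$, Proposition~\ref{prop:slow} applies to $\gamma$. As $F$ is transversal at $w$, we get vector fields $v_1,\dotsc,v_q$ along the arc which satisfy \eqref{eq:slow} and for which the vectors $dF(v_j(0))$ form a basis of $\CC^q$. We take the support of $\chi$ small enough for all of them. Some linear combination $v$ of the $v_j$, with coefficients holomorphic in $\tau$, satisfies
\[ dF(v)=(1,u_2,\dotsc,u_q) . \]
It satisfies \eqref{eq:slow} too. For $t\neq0$, we regard $v$ as a tangent vector of $N$. Then
\[ v(t^m)=1,\qquad v(u_i)=\frac{v(F_i)-u_i\,v(F_1)}{F_1}=0 . \]
The derivatives along $v$ of the ambient coordinates of $T$ are bounded. So all $v(y_k)$ are bounded, and
\[ \frac{\partial}{\partial t}=m\,t^{m-1}\Big(v-\sum_k v(y_k)\frac{\partial}{\partial y_k}\Big). \]
With \eqref{eq:slow} and \eqref{eq:along}, this gives $\frac{d}{dt}\log h(\gamma(t))=O(|\log t|)$ for small real $t>0$. The function $|\log t|$ is integrable at $0$. Thus $h(\gamma(t))$ stays bounded as $t$ decreases to $0$, and Lemma~\ref{lem:finite} applies to $X_w$.
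\end{proof}

\subsection{Surfaces with trivial canonical sheaf}
Let $Z$ be a normal projective surface with $\omega_Z\cong\cO_Z$ and $H^1(\cO_Z)=0$. Let $X$ be a small neighbourhood of its singular set and $j\colon Z^\circ\to Z$ the inclusion of the smooth part. We have $\Theta_Z=j_*\Theta_{Z^\circ}$, so the Leray spectral sequence of $j$ contains an exact sequence
\begin{equation} \label{eq:delta}
 H^1(Z^\circ,\Theta)\to H^1(X^\circ,\Theta)\xrightarrow{\ \delta\ }H^2(Z,\Theta_Z).
\end{equation}

\begin{lemma} \label{lem:delta}
For every good resolution $\tX$, we have $\delta(P(\tX))=H^2(Z,\Theta_Z)$.
\end{lemma}

\begin{proof}
Let $\sigma\colon\tZ\to Z$ be the corresponding resolution and $\cF:=\Omega^1_{\tZ}(\log\Gamma)$. A generator of $\omega_Z$ gives a map $R\sigma_*\cF\to Rj_*\Theta_{Z^\circ}$. The induced map $\sigma_*\cF\to\Theta_Z$ is bijective outside a finite set, hence bijective on $H^2$. So it suffices to show that the first map in the exact sequence
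\[ H^0(Z,R^1\sigma_*\cF)\to H^2(Z,\sigma_*\cF)\to H^2(\tZ,\cF) \]
is onto. We prove that the last group vanishes. Its dual is $H^0(\tZ,\cF(-\Gamma))$.

A section $\alpha$ of $\cF(-\Gamma)$ is a holomorphic, hence closed, $1$-form on the projective surface $\tZ$. Its pull-back to each component of $\Gamma$ is zero. So its periods on $\Gamma$ vanish, and $\alpha=df$ for a holomorphic function $f$ near $\Gamma$. There we have $\overline\alpha=\overline\partial\,\overline f$. The class of $\overline\alpha$ in $H^1(\tZ,\cO)$ thus maps to zero in $R^1\sigma_*\cO$, and so it comes from $H^1(Z,\cO_Z)=0$. By Hodge theory, $\alpha=0$.
\end{proof}

Let $f\colon\cZ'\to R'$ be the Kuranishi family of $Z$. It is complete at all points near the origin \cite{Gr}. The group $\Pic Z$ is finitely generated, since $H^1(\cO_Z)=0$. Let $L_1,\dotsc,L_\rho$ be a basis modulo torsion. The intersection matrix of the $L_i$ is non-degenerate by the Hodge index theorem. The sheaf $R^2f_*\cO$ is invertible and commutes with base change, and $c_1(L_i)$ defines a section $g_i$ of it. By the exponential sequence, $L_i$ extends over a given deformation if and only if $g_i$ vanishes on its base. Put
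\[ R:=\{g_1=\dotsb=g_\rho=0\}\subset R' . \]
Torsion classes map to zero in $R^2f_*\cO$, so all line bundles on $Z$ extend over $R$. Let $S$ be the base of the semiuniversal deformation of the singular points of $Z$.

\begin{lemma} \label{lem:equations}
Put $q:=h^2(Z,\Theta_Z)$. There are an integer $k$ and a map germ $F\colon S\times\CC^k\to\CC^q$ such that $R\cong F^{-1}(0)$ as complex spaces, and the projection to $S$ induces the deformation of the singular points.
\end{lemma}

\begin{proof}
Choose a map $R'\to S$ inducing the deformation of the singular points. The kernel of its differential is $V:=H^1(Z,\Theta_Z)$. So it extends to an embedding $R'\subset S\times V$ whose differential is the identity on $V$. Let $I$ be the ideal of $R'$ in the local ring $(\cO,\fm)$ of $S\times V$.

The usual obstruction argument shows that $I$ is generated by $q$ elements. We recall it. For large $\nu$, the surjection $\cO/(\fm I+\fm^\nu)\to\cO/(I+\fm^\nu)$ has kernel $I/\fm I$. Over the smaller ring we have a deformation of $Z$, and the family over $S$ lifts its singular points to the larger ring. The obstruction to gluing these to a global lifting lies in $H^2(Z,\Theta_Z)\otimes I/\fm I$. It defines a linear map $(I/\fm I)^*\to H^2(Z,\Theta_Z)$.

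A non-zero element of the kernel would give an intermediate Artinian subspace of $S\times V$, not contained in $R'$, over which a global lifting exists. This lifting is induced by a map to $R'$ extending the given one. The $S$-component of that map is the projection, because $S$ is semiuniversal. Its $V$-component can be made equal to the projection by adding a tangent vector in $V$. Then the subspace lies in $R'$, a contradiction. Hence $\dim I/\fm I\leq q$.

It remains to eliminate the equations $g_i$. Up to a non-zero constant, the differential of $g_i$ on $V$ is the cup product with $c_1(L_i)\in H^1(Z,\Omega^1_Z)$. A generator of $\omega_Z$ gives a map $\Omega^1_Z\to\Theta_Z$. Let $\xi_l\in V$ be the image of $c_1(L_l)$. Then $dg_i(\xi_l)$ corresponds to $c_1(L_i)\wedge c_1(L_l)\in H^2(Z,\omega_Z)$. Computing on a resolution, we see that this is a fixed non-zero multiple of the intersection number $L_i.L_l$. So the $dg_i$ are linearly independent on $V$. Extend the $g_i$ to $S\times V$. By the implicit function theorem, their zero space is isomorphic over $S$ to $S\times\CC^k$. Let $F$ be the restriction of $q$ generators of $I$.
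\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $q=h^2(Z,\Theta_Z)$. Consider the versal family over $T:=S\times\CC^k$, and let $B\subset T$ be the smoothing component determined by the chosen ones. For $w\in R$ near $0$, the fibre $Z_w$ is again a normal projective surface with trivial canonical sheaf and $H^1(\cO)=0$. Its singular points are those of $X_w$.

It suffices to find points of $R\cap B$ with smooth fibre arbitrarily close to $0$. For then there is a smoothing arc in $R\cap B$ at $0$, and it induces the required family. If $q=0$, then $R=T$ and we are done.

Let $q>0$. We claim that every neighbourhood of $0$ contains a point $w\in R\cap B$ with $h^2(Z_w,\Theta)<q$. Suppose not, and shrink $T$ so that $h^2(Z_w,\Theta)\geq q$ for all $w\in R\cap B$. Fix such a point $w$, and let $\delta_w$ be the map \eqref{eq:delta} for $Z_w$. There is a smoothing arc at $w$, as $w\in B$. So Proposition~\ref{prop:slow} and Lemma~\ref{lem:delta} show that
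\[ \delta_w\circ\kappa_w\colon T_wT\to H^2(Z_w,\Theta) \]
is surjective. Its kernel thus has codimension at least $q$. A vector in $\ker dF_w=T_wR$ gives a first order deformation of $Z_w$, so it lies in this kernel by \eqref{eq:delta}. But $\ker dF_w$ has codimension at most $q$. Hence the two kernels are equal, and $dF_w$ is the composition of $\delta_w\circ\kappa_w$ with an isomorphism $H^2(Z_w,\Theta)\cong\CC^q$. By Lemma~\ref{lem:delta}, $F$ is transversal at $w$.

Proposition~\ref{prop:transversal} now gives $w\in R\cap B$ such that $Z_w$ has at most rational double points. Its minimal resolution is a K3 surface, so $H^2(Z_w,\Theta)=0$ by \cite{BW}. This contradiction proves the claim.

Let $w$ be as in the claim. By versality, the germ $(T,w)$ is the product of a smooth germ and the semiuniversal bases of the singular points of $Z_w$. So a branch of $B$ at $w$ determines a smoothing component for each of these points. The induction hypothesis gives a smoothing of $Z_w$ with germs in these components, to which all line bundles extend. By completeness, it is induced by an arc in $R'$ at $w$. The arc lies in $R$ because the $L_i$ extend, and in $B$ by the choice of components. Thus $R\cap B$ has points with smooth fibre arbitrarily close to $w$.
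\end{proof}

\subsection{Fuchsian singularities}
\begin{proof}[Proof of Theorem~\ref{thm:fuchs}]
Assume (i), choose a smoothing component, and apply Theorem~\ref{thm:main} to $Z_A$. Let $G$ be a component of the boundary star. It is a smooth connected Cartier divisor and $H^1(\cO_{Z_A})=0$. Hence $H^1(\cO(-G))=0$, and $H^1(\cO(G))=0$ by duality. The line bundle $\cO(G)$ extends to the smoothing, and so does the section defining $G$. Smoothness and transversality of the resulting curves are open conditions. This proves (ii) and the last assertion. Taking cores shows that (ii) implies (iii).

For the last implication, first suppose that the marked curve is the core of a star on a K3 surface $Y$. We sweep out the cone, following \cite[\S6]{P}. The rational divisor
\begin{equation} \label{eq:H}
 H:=E+\sum_{i,j}\tfrac{j}{\alpha_i}E^i_j
\end{equation}
satisfies $H.E^i_j=0$ and $H.E=\deg D>0$, so it is nef and big. Contracting all curves orthogonal to $H$ gives a surface $\overline Y$ with rational double points, on which the image $\overline E$ of $E$ is ample. By adjunction, the orbifold normal bundle of $\overline E$ is its orbifold canonical bundle. This gives exact sequences, compatible with products,
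\[ 0\to\cO_{\overline Y}((k-1)\overline E)\to\cO_{\overline Y}(k\overline E)\to\cO_C(\lfloor kD\rfloor)\to0 . \]
We have $H^1(\cO_{\overline Y})=0$, and $H^1(\cO_{\overline Y}(k\overline E))=0$ for $k>0$ by Kawamata-Viehweg vanishing. Let $t$ be the section defining $\overline E$ in the ring $A':=\bigoplus_{k\geq0}H^0(\cO_{\overline Y}(k\overline E))$. Then $A'/tA'\cong A$. So $t\colon\Spec A'\to\CC$ is a deformation of $\Spec A$ with general fibre $\overline Y\setminus\overline E$. Rational double points are smoothable, and (i) follows by openness of versality.

Finally, smoothability is a closed condition on the marked curve. The dimensions of the $A_k$ depend only on the signature, so the singularities form a flat family over the Kuranishi space of the marked curve. Suppose that smoothable members accumulate at the origin. By openness of versality, points with smooth fibre then accumulate at the origin of the semiuniversal base of the central member. Hence this member is smoothable.
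\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{The interpretation: Milnor fibres, moduli and Coxeter functors}
Theorem~\ref{thm:fuchs} turns questions on smoothings into questions on curves in K3 surfaces. We work out three of them. Put $n:=\sum_i(\alpha_i-1)$. As in \cite{EP}, let $V_-$ be the lattice spanned by the components of a star. It has signature $(1,n)$.

\subsection{Milnor fibres}
\begin{corollary} \label{cor:milnor}
Let $M$ be the open Milnor fibre of any smoothing of a Fuchsian singularity. Then $M$ is diffeomorphic to $Y\setminus\cE$ for a star $\cE$ of the same signature on a projective K3 surface $Y$. The radical of the Milnor lattice $H_2(M,\ZZ)$ has rank $2g$, and the quotient by the radical is the orthogonal complement of $V_-$ in $H^2(Y,\ZZ)$.
\end{corollary}

\begin{proof}
The Milnor fibre depends only on the smoothing component, so we may use a family as in Theorem~\ref{thm:fuchs}(ii). Outside a Milnor ball, the family of pairs $(Z_t,\cE_t)$ is differentiably trivial. The part of $\Spec A$ outside the ball is a collar of the link, by the $\CC^*$-action. This proves the first claim. Duality gives $H_2(M,\ZZ)\cong H^2(Y,\cE;\ZZ)$. The rest follows from the exact sequence $0\to H^1(\cE)\to H^2(Y,\cE)\to H^2(Y)\to H^2(\cE)$ and the non-degeneracy of $V_-$.
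\end{proof}

\subsection{The smoothable locus}
\begin{corollary}
For a given signature, the smoothable Fuchsian singularities form a closed subset of $M_{g,r}$ of dimension at most $19+g-n$. It is empty if $n>19$. The general singularity of this signature is not smoothable if
\[ 2g+\alpha_1+\dotsb+\alpha_r>22 . \]
\end{corollary}

\begin{proof}
The subset is the closure of $\cK$. The pairs $(\overline Y,\overline E)$ from the proof of Theorem~\ref{thm:fuchs} are polarised of fixed degree. So they form a bounded family, and $\cK$ is constructible. A K3 surface with a star has Picard number at least $n+1$. Hence $n\leq19$, and these surfaces have at most $19-n$ moduli. The chains are rigid and $\dim|E|=g$. This gives the bound. The last statement follows by comparison with $\dim M_{g,r}=3g-3+r$.
\end{proof}

The inequality contains the classical bound $\alpha_1+\alpha_2+\alpha_3\leq22$ for smoothable triangle singularities and the bound $g\leq11$ for general canonical cones. The dimension estimate also applies to special curves. For example, the canonical cone of a general hyperelliptic curve of genus $g\geq21$ is not smoothable, although its Gaussian map is far from surjective.

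In the other direction, lattice theory provides smoothable singularities in every genus.

\begin{proposition}
If $V_-$ embeds primitively into the K3 lattice, then some Fuchsian singularity of this signature is smoothable. This is the case whenever $\sum_i\alpha_i\leq20$.
\end{proposition}

\begin{proof}
We use standard facts on K3 surfaces \cite{Huy}. There is a K3 surface $Y$ with $\Pic Y\cong V_-$. The orthogonal complement of the class \eqref{eq:H} in $V_-$ is the root lattice spanned by the $E^i_j$. After applying reflections and a sign, we may assume that $H$ is nef and that the $E^i_j$ are irreducible curves. The class $E$ is effective by Riemann-Roch.

Every other irreducible curve has a positive coefficient of $E$. So each member of $|E|$ has the form $G+Q$, with $G$ irreducible and $Q$ an effective sum of the $E^i_j$. If $Q\neq0$, then $G.Q=E.Q-Q^2\geq2$, and so
\[ G.E=G^2+G.Q\geq0,\qquad G^2=E^2-2E.Q+Q^2\leq2g-4 . \]
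For $g=0$, the second inequality forces $Q=0$, so $E$ is a smooth rational curve. For $g\geq1$, the first shows that $E$ is nef. If $g=1$, then $|E|$ is an elliptic pencil, as $E$ is primitive. If $g\geq2$ and $|E|$ had base points, then $E$ would be the sum of a rational curve and $g$ times an elliptic curve. The coefficient of $E$ rules this out. So $|E|$ contains a smooth connected curve, and $Y$ contains a star.

The discriminant group of $V_-$ has at most $\max(r,1)$ generators; for $r\geq1$, the dual basis vectors of $E^1_1,\dotsc,E^r_1$ suffice. By \cite[Corollary~1.12.3]{Ni}, a primitive embedding exists if $n\leq19$ and $22-(n+1)>\max(r,1)$. Both hold when $n+r=\sum_i\alpha_i\leq20$.
\end{proof}

In the range $20<\sum_i\alpha_i\leq19+r$, a signature has smoothable members exactly when some K3 surface contains a star of that signature. We do not list these signatures.

\subsection{Coxeter functors}
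Ebeling and Ploog show that the Poincar\'e series of $A$ is the quotient of the characteristic polynomials of two isometries, $\tau_+$ of $V_+=V_-\oplus U$ and $\tau_0$ of $V_0=V_-\oplus\ZZ u$. Here $U$ is the hyperbolic plane and $u\in U$ is a primitive isotropic vector. In \cite[\S4]{EP}, they lift these isometries to autoequivalences of the derived category of a K3 surface $Y$. The assumption of negative smoothability enters only through the existence of a star on $Y$.

By Corollary~\ref{cor:milnor}, their construction applies to every smoothable Fuchsian singularity, and $Y$ can be chosen to compactify the Milnor fibre of any given smoothing. The Milnor lattice modulo its radical is then the orthogonal complement of $V_+$ in the Mukai lattice of $Y$. Conversely, Theorem~\ref{thm:fuchs} shows that a K3 surface with a star exists only for signatures of smoothable singularities. So these signatures are exactly the range of their construction.

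\end{document}
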